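\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=3cm]{geometry}
\setenumerate{label={\normalfont(\arabic*)}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\rat}{\overline{\mathrm{Ch}}{}}
\newcommand{\io}{\mathfrak{i}_0}
\newcommand{\uh}{\hat{u}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\sep}{\mathrm{sep}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Singular quadrics and the $\hat u$-invariant]{Rationality of cycles over function fields of singular quadrics and the $\hat u$-invariant in characteristic 2}
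\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a field $F$ of characteristic $2$, the largest dimension $\uh(F)$ of an anisotropic quadratic form, singular forms included, is never $5$ and never $2^j-1$ with $j\geq 2$. Powers of $2$ and the number $6$ have long been known to occur. We show that every other positive integer occurs, with the possible exception of the numbers $2^j-3$ with $j \geq 4$. The main ingredient is a version of Vishik's Main Tool Lemma for arbitrary anisotropic quadrics in characteristic $2$, including those without a smooth point. It says that mod-$2$ cycles of small codimension on a projective homogeneous variety descend from the function field of the quadric to the base field. Its proof counts secant lines and uses no cohomological operations.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field. Kaplansky's problem asks which integers arise as the largest dimension of an anisotropic quadratic form over $F$. In characteristic not $2$ the values $3$, $5$ and $7$ are impossible, and Kaplansky expected only powers of $2$. Merkurjev then realized all even numbers (\cite{Merkurjev}), Izhboldin realized $9$ (\cite{Izhboldin}), and Vishik realized $2^j+1$ for $j\geq 3$ (\cite{Vishik2}). A recent preprint of Karpenko realizes as a $u$-invariant every integer other than $2^j-1$ and $2^j-3$ (\cite{Karpenko}).

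In characteristic $2$ an anisotropic form may be singular. Following Baeza (\cite{Baeza}), one writes $u(F)$ for the supremum of the dimensions of the nonsingular anisotropic forms, and $\uh(F)$ for the supremum over all anisotropic forms. Mammone, Tignol and Wadsworth showed that $u$ takes every even value (\cite{MTW}). Much less has been known about $\uh$. It is never $5$ and never $2^j-1$ with $j\geq 2$ (see \cite{Baeza, MMW}). To our knowledge, the only finite values realized so far are $6$ and the powers of $2$ (see \cite{MMW, MTW}). We prove the following.

\begin{theorem} \label{THMmain}
Let $N$ be a positive integer which is neither $2^j-1$ with $j\geq 2$ nor $2^j-3$ with $j \geq 3$. Then there is a field $F$ of characteristic $2$ with $\uh(F)=N$.
\end{theorem}

This determines the values of $\uh$ except for the numbers $13, 29, 61,\ldots$, which we are unable to decide.

The difficulty lies in the singular forms. If $\uh(F)=N$, then $[F:F^2]\leq N$, so every central simple algebra of exponent $2$ over $F$ has index at most $N$. Merkurjev's method needs a Clifford algebra of index $2^{N/2-1}$, and is therefore unavailable for $N\geq 10$. Vishik's method replaces the Clifford algebra by cycles on orthogonal Grassmannians. It rests on his Main Tool Lemma (\cite{Vishik1}): in characteristic $0$, a mod-$2$ cycle of codimension less than $\frac12\dim Q$ which is rational over the function field of a smooth quadric $Q$ is already rational over the base field. Vishik's proof uses symmetric operations in algebraic cobordism, and a later proof by Fino uses Steenrod operations (\cite{Fino}). Both need $Q$ to be smooth. Scully and Zhu, building on work of Karpenko, have developed a theory of rational cycles on products of generically smooth quadrics (\cite{SZ}). To bound $\uh$, however, one must also pass to function fields of quasilinear quadrics, which are nowhere smooth. We therefore prove a Main Tool Lemma for all anisotropic quadrics in characteristic $2$, by a different argument. \vspace{.5\baselineskip}

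\noindent {\bf Overview.} Section \ref{SECprelim} collects the results that we quote. The descent theorem (Theorem \ref{THMdescent}) is proved in \S\ref{SECdescent}. A cycle over the function field of $Q$ is a family of subvarieties of $Q$, and the secant lines of these subvarieties give a cycle over $F$. We recover the original cycle modulo $2$ from the secants through the generic point of $Q$. The use of pairs of points is suggested by Vishik's symmetric operations and by Rost's degree formula.

After some computations on orthogonal Grassmannians in \S\ref{SECgrass}, we obtain the even values of $\uh$ in \S\ref{SECeven}, over fields for which we determine all the types of anisotropic forms. The odd values are treated in \S\ref{SECodd}. There we follow Vishik's idea of comparing the two highest Grassmannians (\cite{Vishik2}). We know \cite{Karpenko} only through its main statement, and the part of \S\ref{SECodd} that concerns smooth quadrics may well overlap with it. In \S\ref{SECremaining} we recall why the excluded values do not occur. \vspace{.5\baselineskip}

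\noindent {\bf Terminology and Notation.} All fields have characteristic $2$, and separable extensions need not be algebraic. We write $\CH$ for integral Chow groups and $\Ch$ for Chow groups modulo $2$. We use freely the localized top Chern class of a section of a vector bundle (\cite[\S 14.1]{Fulton}). As a refined Gysin class, it commutes with flat pullback and with intersection by divisors, and it can be computed in two steps along an exact sequence of bundles (\cite[Ch. 6]{Fulton}).

\section{Preliminaries on Quadratic Forms and Cycles} \label{SECprelim}

General references for this section are \cite{EKM} and \cite[\S 2]{SZ}.

\subsection{Quadratic Forms}
A quadratic form $\psi$ over $F$ has \emph{type} $(r,s)$ if
$$\psi\simeq [a_1,b_1]\perp\cdots\perp[a_r,b_r]\perp\langle c_1,\ldots,c_s\rangle,$$
where $[a,b]=ax^2+xy+by^2$ and $\langle c\rangle=cx^2$. It is \emph{quasilinear} if $r=0$ and \emph{nonsingular} if $s=0$. We write $\io(\psi)$ for the largest dimension of a subspace on which $\psi$ vanishes. Anisotropic forms stay anisotropic over purely transcendental extensions and over extensions of odd degree (Springer's theorem). Anisotropic quasilinear forms stay anisotropic over all separable extensions.

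\begin{lemma} \label{LEMSpringer}
Let $\psi$ be any quadratic form on a vector space $V$. If the quadric $\{\psi=0\}\subseteq\PP(V)$ carries a $j$-dimensional cycle of odd degree, then $\io(\psi)>j$.
\begin{proof}
Write $\psi\simeq\psi_{\mathrm{an}}\perp w\cdot\mathbb{H}\perp \delta\cdot\langle 0\rangle$, so that $\io(\psi)=w+\delta$. Over $F(t_1,\ldots,t_w)$, the anisotropic form $\psi_{\mathrm{an}}\perp\langle t_1,\ldots,t_w\rangle$ is the restriction of $\psi$ to a subspace of codimension $\io(\psi)$. If $j\geq\io(\psi)$, then $\psi$ is anisotropic on a subspace of codimension $j$. Intersecting the cycle with that subspace gives a $0$-cycle of odd degree on an anisotropic quadric. This contradicts Springer's theorem.
\end{proof}
\end{lemma}

\subsection{Function Fields of Quadrics}
Let $\psi$ be anisotropic of type $(r,s)$ and dimension $\geq 2$. Let $F(\psi)$ be the function field of its quadric, which is separable over $F$ when $r\geq 1$. Put $\dim_{\mathrm{Izh}}\psi=\dim\psi-\io(\psi_{F(\psi)})$. By Hoffmann and Laghribi (\cite[Lem. 4.1, Thm. 1.1]{HL}),
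\begin{equation} \label{EQHL}
\dim\psi>2^k \quad\Longrightarrow\quad \dim_{\mathrm{Izh}}\psi\geq 2^k,
\end{equation}
and in this case anisotropic forms of dimension $\leq 2^k$ stay anisotropic over $F(\psi)$. We define
$$\kappa(\psi):=\begin{cases} r+s & \text{if } r\geq 1,\\ \dim_{\mathrm{Izh}}\psi & \text{if } r=0.\end{cases}$$
The isotropy index of a quasilinear form does not change under separable extensions. In both cases we therefore have
\begin{equation} \label{EQkappa}
\io(\psi_L)\leq\dim\psi-\kappa(\psi)\quad\text{for every separable extension } L/F(\psi).
\end{equation}

\subsection{Rational Cycles}
Let $T$ be a \emph{projective homogeneous variety} over $F$, that is, a variety of parabolic subgroups of a connected reductive group. Then $T_{F_\sep}$ is cellular. Its Chow group is free and unchanged by further field extensions, and we denote it by $\CH(\overline T)$. For every scheme $W$ of finite type over a field containing $F_{\sep}$, the K\"unneth formula $\CH(W\times T)=\CH(W)\otimes\CH(\overline T)$ holds.

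For an extension $E/F$, let $\rat(T_E)$ be the image of $\Ch(T_E)$ in $\Ch(\overline T)$. Its elements are called \emph{$E$-rational}.

\subsection{Steenrod Operations}
These are needed only for the odd values. Primozic (\cite{Primozic}) constructs a ring endomorphism $S=\sum_q S^q$ of the mod-$2$ Chow ring of a smooth variety in characteristic $2$. It commutes with pullbacks and field extensions. On $\Ch^m$, the operation $S^0$ is the identity, $S^m$ is squaring, and $S^q=0$ for $q>m$. If $W$ and $T$ are smooth and projective and $p\colon W\times T\to T$ is the projection, then (\cite[Prop. 7.1]{Primozic})
\begin{equation} \label{EQRR}
S(p_*\alpha)=p_*\big(c(T_W)^{-1}S(\alpha)\big).
\end{equation}
On split flag varieties, $S$ is given by the same formulas as in characteristic $0$.

\section{Rational Cycles over Function Fields of Arbitrary Quadrics} \label{SECdescent}

\subsection{Statements}
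Let $\psi$ be an anisotropic form of type $(r,s)$ and dimension $\geq 2$ over $F$, and let $T$ be a projective homogeneous variety over $F$.

\begin{theorem} \label{THMdescent}
Suppose that $m<\kappa(\psi)$ and $\io(\psi_{F(T)})\leq\dim\psi-2-m$. Then every $F(\psi)$-rational element of $\Ch^m(\overline T)$ is $F$-rational.
\end{theorem}

Since $F(T)/F$ is separable, we have $\io(\psi_{F(T)})\leq r$. This gives:

\begin{corollary} \label{CORdescent}
We have $\rat^m(T_{F(\psi)})=\rat^m(T)$ in each of the following cases:
\begin{enumerate}
\item $r\geq 1$ and $m\leq r+s-2$;
\item $r=0$ and $m<\dim_{\mathrm{Izh}}\psi$.
\end{enumerate}
\end{corollary}

The rest of this section proves the theorem. We may assume that $m\geq 1$.

\subsection{Reduction to a Dominant Family}
It is enough to treat the class of an integral subvariety of codimension $m$ in $T_{F(\psi)}$. If its function field is inseparable over $F(\psi)$, then its components over an algebraic closure have even multiplicity, and its class in $\Ch(\overline T)$ is zero. So we assume that this function field is separable over $F(\psi)$.

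The reductive group $G$ acting on $T$ is unirational (\cite[Thm. 18.2]{Borel}). Choose a dominant rational map $\mathbb{A}^j\dashrightarrow G$ with $j\geq 1$, and view it as a point $g$ of $G$ over $K:=F(\psi)(u_1,\ldots,u_j)$. Let $Z_K\subset T_K$ be the translate of our subvariety by $g$. It has the same class in $\Ch(\overline T)$, and its function field $L$ is separable over $K$. Since the action is transitive, the generic point of $Z_K$ lies over the generic point of $T$.

Now $K$ is the function field of the quadric of $\psi\perp j\cdot\langle 0\rangle$. For the rest of the proof, we replace $\psi$ by this form. Let $V$ be its underlying space, $Q\subset\PP(V)$ its quadric, and $n=\dim Q$. The hypotheses and \eqref{EQkappa} give:
\begin{itemize}
\item[(a)] $n>m$ and $\io(\psi_{F(T)})\leq n-m$;
\item[(b)] $\io(\psi_M)\leq n-m+1$ for every separable extension $M/K$.
\end{itemize}
Let $Z\subset Q\times T$ be the closure of $Z_K$. It is integral of codimension $m$, has function field $L$, and dominates both factors. Its generic fibre over $T$ is an integral subvariety $C\subset Q_{F(T)}$ of dimension $n-m$. By (a) and Lemma \ref{LEMSpringer},
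\begin{equation} \label{EQeven}
\deg C \text{ is even.}
\end{equation}

Let $o\in Q(K)$ be the generic point. The lines through $o$ form a projective space $\PP^n_K$. Those contained in $Q$ form a closed subset $\Phi$, which is the quadric of the form induced by $\psi$ on $o^\perp/o$. Over any extension of $K$, this form has smaller isotropy index than $\psi$. By (b) and Lemma \ref{LEMSpringer},
\begin{equation} \label{EQFano}
\text{$(n-m)$-dimensional cycles on $\Phi_M$ have even degree if $M/K$ is separable.}
\end{equation}

\subsection{The Secant Cycle}
Let $\GG$ be the Grassmannian of lines in $\PP(V)$, and let $\GG^\circ$ be the open set of lines not contained in $Q$. Set
$$B:=\GG^\circ\times T,\qquad \widetilde B:=\{(x,\ell,y)\in Q\times\GG^\circ\times T\;|\;x\in\ell\}.$$
The projection $\nu\colon\widetilde B\to B$ is finite and flat of degree $2$, with fibres $\ell\cap Q$. It may be inseparable. The projection $\tau\colon\widetilde B\to Q\times T$ makes $\widetilde B$ an open subscheme of a $\PP^n$-bundle.

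The local ring of $Q\times T$ at the generic point of $Z$ is a local ring of $T_K$, so it is regular of dimension $m$. Hence there are an affine open set $U\subset\PP(V)\times T$ meeting $Z$ and functions $f_1,\ldots,f_m$ on $U$ such that $Z\cap U$ is the scheme
$$\psi=f_1=\cdots=f_m=0.$$
Let $B_U\subseteq B$ be the open set of points whose whole $\nu$-fibre lies in $\tau^{-1}(U)$. Over $B_U$, the $f_i$ define a section of the vector bundle $(\nu_*\OO_{\widetilde B})^m$, which has rank $2m$. Choose a cycle on the zero scheme of this section that represents its localized top Chern class. Let $D$ be the closure of that cycle in $\GG\times T$. It has codimension $2m$ and is defined over $F$.

Since $\nu$ is open, the points of $B$ whose whole fibre lies in $\tau^{-1}(Z)$ form a closed set. This set contains the support of $D|_B$. Hence the flat pullback $\nu^*(D|_B)$ is supported on $\tau^{-1}(Z)$. Its fibre over the generic point of $Z$ is a cycle $\Delta$ of dimension $n-m$ on $\PP^n_L\setminus\Phi_L$. \vspace{.5\baselineskip}

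\noindent {\bf Claim.} The closure of $\Delta$ in $\PP^n_L$ has odd degree. \vspace{.5\baselineskip}

We first deduce the theorem. Let $\iota\colon\PP^n_K\to\GG_K$ be the inclusion, $h$ the hyperplane class of $\PP^n_K$, and $p$ any projection to $T_K$. Consider
$$\gamma:=p_*\big(h^{n-m}\cdot(\iota\times\mathrm{id})^*D_K\big)=p_*\big((\iota_*h^{n-m}\times 1)\cdot D_K\big)\in\CH^m(T_K).$$
Since $\CH(\GG_K)=\CH(\GG)$, the second expression shows that $\gamma$ comes from $\CH^m(T)$.

The generic fibre of $\widetilde B\to Q$ is $(\PP^n_K\setminus\Phi)\times T_K$. On this open set, $(\iota\times\mathrm{id})^*D_K$ agrees with the flat pullback $\nu^*(D|_B)$. By localization,
$$(\iota\times\mathrm{id})^*D_K=\Gamma+\Gamma',$$
where $\Gamma$ is the closure of that flat pullback and $\Gamma'$ is supported on $\Phi\times T_K$. The cycle $\Gamma$ is supported on $\PP^n_K\times Z_K$, and its generic fibre over $Z_K$ is the closure of $\Delta$. By the claim, $p_*(h^{n-m}\Gamma)$ is an odd multiple of $[Z_K]$.

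Over $K_\sep$, the K\"unneth formula gives $\Gamma'=\sum c_i\times y_i$ with $c_i\in\CH(\Phi_{K_\sep})$. Thus
$$p_*(h^{n-m}\Gamma')=\sum\deg(h^{n-m}c_i)\,y_i,$$
which is even by \eqref{EQFano}. So $\gamma$ and $[Z_K]$ have the same image in $\Ch(\overline T)$. This proves the theorem, given the claim.

\subsection{Proof of the Claim}
We begin with a description of $\Delta$. Over $\widetilde B$, the divisor $\ell\cap Q$ on the universal line is a sum $x+x'$ of two sections, where $x$ is the tautological one. The pullback of $\nu_*\OO_{\widetilde B}$ is $\OO_{x+x'}$, and there is an exact sequence
$$0\to\OO_{x'}(-x)\to\OO_{x+x'}\to\OO_x\to 0.$$
We can therefore compute $\nu^*D$ over $B_U$ in two steps. Cutting by the functions $f_i(x)$ gives $\tau^{-1}(Z)$ with multiplicity $1$. On $\tau^{-1}(Z)$ the $f_i$ become sections of $\OO_{x'}(-x)$, and we then cut by these.

Now pass to the generic point of $Z$. Then $x$ becomes the point $o\in C(L)$, and $U$ becomes an open neighbourhood $U_L$ of $o$ in $\PP(V_L)$. The cycle $\Delta$ is supported on
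$$R:=\{\ell\in\PP^n_L\setminus\Phi_L\;|\;x'(\ell)\in C_L\}.$$
Let $R^\circ\subseteq R$ be the open set where $x'(\ell)\in U_L$. We have just seen that $\Delta|_{R^\circ}$ represents the localized top Chern class of the section $(f_1,\ldots,f_m)$ of $\OO_{x'}(-o)^m$.

For $\ell\in R\setminus R^\circ$ we have $x'(\ell)\neq o$, so $x'(\ell)$ determines $\ell$. Therefore
$$\dim(R\setminus R^\circ)\leq\dim(C_L\setminus U_L)<n-m,$$
and the restriction $\CH_{n-m}(R)\to\CH_{n-m}(R^\circ)$ is an isomorphism.

Let $\sigma\colon\widetilde\PP\to\PP(V_L)$ be the blow-up of $o$. Write $\Sigma\simeq\PP^n_L$ for its exceptional divisor and $\varpi\colon\widetilde\PP\to\PP^n_L$ for the natural $\PP^1$-bundle. The equations $\psi,f_1,\ldots,f_m$ vanish at $o$. Over $\sigma^{-1}(U_L)$ they therefore define a section of
$$\big(\sigma^*\OO(2)\oplus\OO^m\big)(-\Sigma).$$
By the same dimension bound, its localized top Chern class extends uniquely to a class $\rho\in\CH_{n-m}(\sigma^{-1}(C_L))$.

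Over $\PP^n_L\setminus\Phi_L$, the first component of this section cuts out the section $x'$ of $\varpi$. The other components restrict to the sections $f_i$ of $\OO_{x'}(-o)$. So $\varpi_*\rho$ and $\Delta$ have the same class on $R^\circ$, hence on $R$, and hence on $\PP^n_L\setminus\Phi_L$. Since $L/K$ is separable, \eqref{EQFano} reduces the claim to showing that $\deg\varpi_*\rho$ is odd.

Let $H$ be the pullback to $\widetilde\PP$ of the hyperplane class of $\PP(V_L)$. Then $\varpi^*h=H-\Sigma$ and $H\Sigma=0$. Away from $\Sigma$, our $m+1$ equations cut out $C_L$ in codimension $m+1$. As $n>m$, it follows that $\sigma_*\rho=[C_L]$. On $\Sigma$ the bundle restricts to $\OO(1)^{m+1}$, so $\Sigma\cdot\rho$ is the class of a linear subspace of $\Sigma$. Since $-\Sigma$ restricts to the hyperplane class of $\Sigma$, we get
$$\deg\varpi_*\rho=\deg(H^{n-m}\rho)+\deg\big((-\Sigma)^{n-m}\rho\big)=\deg C-1.$$
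This is odd by \eqref{EQeven}. The claim and Theorem \ref{THMdescent} follow. \qed

\section{Rational Cycles on the Two Highest Orthogonal Grassmannians} \label{SECgrass}

In this section $\varphi=\varphi_0\perp\langle c\rangle$ is a form of type $(d,1)$ over $F$, with $d\geq 1$ and $c\neq 0$.

\subsection{The Maximal Grassmannian} \label{SUBSECmaximal}
Let $Y$ be the variety of $d$-dimensional totally isotropic subspaces of $\varphi$, with tautological bundle $\UU_d$. We recall the following from \cite[\S\S 85--87]{EKM}. The ring $\CH(\overline Y)$ has generators $e_k\in\CH^k(\overline Y)$, $1\leq k\leq d$, whose squarefree products form a basis. We have $c_k(\UU_d^\vee)=2e_k$ and $e_1^2=e_2$, and $e_d$ is the class of the subspaces containing a given isotropic line. By a theorem of Vishik (\cite[Thm. 87.7]{EKM}),
\begin{equation} \label{EQJ}
\text{the ring $\rat(Y)$ is generated by those $e_k$ which are $F$-rational.}
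\end{equation}
We also have $S^1(e_k)=ke_{k+1}$ (\cite[\S 89]{EKM}, which carries over by \cite{Primozic}).

Choose $a\in F$ so that the nonsingular form $\varphi^+:=\varphi_0\perp[c,a]$ has trivial Arf invariant.

\begin{lemma} \label{LEMplus}
If $\varphi^+$ is isotropic, then $e_d$ is $F$-rational.
\begin{proof}
Intersection with the space of $\varphi$ identifies a component of the maximal Grassmannian of $\varphi^+$ with $Y$ (\cite[\S 85]{EKM}). The subspaces in this component that contain a given isotropic line form an $F$-subvariety. Over an algebraic closure we may move the line into the space of $\varphi$, so this subvariety has class $e_d$.
\end{proof}
\end{lemma}

\subsection{The Submaximal Grassmannian}
Suppose that $d\geq 3$. Let $X$ be the variety of $(d-1)$-dimensional totally isotropic subspaces of $\varphi$, and let $P\subset X\times Y$ be the variety of flags. Then $P\to Y$ is a projective bundle and $\pi\colon P\to X$ is a smooth conic bundle. Put
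$$w=-c_1(\UU_{d-1}),\qquad \xi=-c_1(\UU_d/\UU_{d-1}).$$
The Chern classes of $\UU_d$ are even, so $\Ch(\overline P)=\Ch(\overline Y)[\xi]/(\xi^d)$. For $y\in\Ch(\overline X)$, we define $\lambda_j(y)\in\Ch(\overline Y)$ by
$$\pi^*y=\sum_{j=0}^{d-1}\lambda_j(y)\,\xi^j.$$

\begin{lemma} \label{LEMlambda} \
\begin{enumerate}
\item $\lambda_1$ commutes with the Steenrod operations.
\item $\Ch^1(\overline X)=\{0,w\}$, and $\pi^*w=\xi$ modulo $2$.
\item If $y\in\Ch^2(\overline X)$ and $\lambda_1(y)=e_1$, then $\lambda_0(y)=e_2$.
\item If $\varphi$ is isotropic, then $\lambda_1(z)=e_d$ for some $z\in\rat^{d+1}(X)$.
\end{enumerate}
\begin{proof}
(1) This follows from $S(\xi^j)=\xi^j(1+\xi)^j$ and $\xi^d=0$.

(2) The Picard group of $\overline X$ is cyclic, and $2e_1=\pi^*w+\xi$ integrally.

(3) The conic bundle lies in the projectivization of $\UU_{d-1}^\perp/\UU_{d-1}$, whose first Chern class is zero. Integrally, we therefore have $\pi_*\xi=2$ and $\pi_*\xi^2=0$. From $2e_1=\pi^*w+\xi$ we get $\pi_*e_1=1$ and $\pi_*e_2=\pi_*e_1^2=w$. Modulo $2$, write $\pi^*y=\alpha e_2+e_1\xi+\beta\xi^2$. Then $0=\pi_*\pi^*y=(\alpha+1)w$, so $\alpha=1$.

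(4) Let $z$ be the class of the subspaces containing a nonzero isotropic vector $v$. Its preimage in $P$ is cut out, inside the locus $v\in\UU_d$, by the section $v$ of $\UU_d/\UU_{d-1}$. So $\pi^*z=e_d\xi$ modulo $2$.
\end{proof}
\end{lemma}

\subsection{The Generic Form}
The following is standard.

\begin{lemma} \label{LEMgeneric}
Let $\mathcal{A}$ be the affine space of quadratic forms in $2d+1$ variables over some field. Let $F_0$ be its function field, and let $\varphi$ be the generic form over $F_0$. Then $\rat^k(Y)=0$ for $k>0$. If $d\geq 3$, then also $\rat^{d+1}(X)=0$.
\begin{proof}
The pairs consisting of a form and a $j$-dimensional subspace on which it vanishes make up a vector bundle over an ordinary Grassmannian. For $j=d$ and $j=d-1$, the generic fibres over $\mathcal{A}$ are $Y$ and $X$. By homotopy invariance and localization, $\CH(Y)$ and $\CH(X)$ are generated by the Chern classes of $\UU_d$ and $\UU_{d-1}$. The former vanish in $\Ch(\overline Y)$, and the latter pull back to powers of $\xi$. Finally, $\xi^{d+1}=0$, and $\pi^*$ is injective on $\Ch(\overline X)$ because $\pi_*e_1=1$.
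\end{proof}
\end{lemma}

\section{Even Values of the $\hat u$-Invariant} \label{SECeven}

We use Merkurjev's tower construction in the following form.

\begin{lemma} \label{LEMtower}
Let $\mathcal{P}$ be a class of extensions of a field $F_0$ which contains $F_0$ and is closed under unions of chains. Let $\mathcal{T}$ be a set of types of forms of dimension $\geq 2$. Suppose that $E(\psi)\in\mathcal{P}$ whenever $E\in\mathcal{P}$ and $\psi$ is an anisotropic form over $E$ with type in $\mathcal{T}$. Then some $F\in\mathcal{P}$ has no anisotropic form with type in $\mathcal{T}$.
\begin{proof}
Given $F_i\in\mathcal{P}$, well-order the forms over $F_i$ with type in $\mathcal{T}$. Pass in turn to the function field of each one that is still anisotropic, taking unions at limit ordinals. This produces $F_{i+1}\in\mathcal{P}$. Take $F=\bigcup_i F_i$.
\end{proof}
\end{lemma}

\begin{theorem} \label{THMeven}
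Let $k$ and $c$ be integers with $2\leq c\leq 2^k$. There is a field $F$ with $[F:F^2]=2^k$ over which an anisotropic form of type $(r,s)$, $r\geq 1$, exists if and only if $r+s\leq c$. In particular,
$$u(F)=2c\qquad\text{and}\qquad\uh(F)=\max(2c,2^k).$$
\begin{proof}
Put $d=c-1$. Take $F_0$ and $\varphi$ as in Lemma \ref{LEMgeneric}, over the ground field $\mathbb{F}_2(t_1,\ldots,t_k)$. Let $\beta$ be the $2^k$-dimensional quasilinear form whose entries are the squarefree monomials in the $t_i$. Let $\mathcal{P}$ consist of the extensions $E$ of $F_0$ such that $\beta_E$ is anisotropic and $e_d$ is not $E$-rational. Let $\mathcal{T}$ consist of $(0,2^k+1)$ and all $(r,s)$ with $r\geq 1$ and $r+s>c$.

Let $\psi$ be anisotropic over $E\in\mathcal{P}$, with type $(r,s)\in\mathcal{T}$. If $r\geq 1$, then $d\leq r+s-2$ and $E(\psi)/E$ is separable. If $r=0$, then $d<2^k\leq\dim_{\mathrm{Izh}}\psi$ by \eqref{EQHL}. In both cases $\beta$ stays anisotropic over $E(\psi)$, and $e_d$ stays nonrational by Corollary \ref{CORdescent}.

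Let $F$ be the field given by Lemma \ref{LEMtower}. Then $[F:F^2]=2^k$, and every anisotropic form with $r\geq 1$ has $r+s\leq c$. By Lemma \ref{LEMplus}, the nonsingular form $\varphi^+_F$ of dimension $2c$ is anisotropic. Its restrictions to subspaces realize every type with $r+s\leq c$.
\end{proof}
\end{theorem}

Given an even $N\geq 4$, take $c=N/2$ and choose $k$ with $2^k\leq N\leq 2^{k+1}$. Then $\uh(F)=N$. Since $\uh(\mathbb{F}_2)=2$, this proves Theorem \ref{THMmain} for even $N$.

\begin{remark}
The bound in Corollary \ref{CORdescent} (2) is sharp for forms of dimension $2^k+1$. Otherwise the same proof would allow $c=2^k+1$, contrary to \eqref{EQbound} below.
\end{remark}

\section{Odd Values of the $\hat u$-Invariant} \label{SECodd}

An algebraically closed field has $\uh=1$. The other odd integers in Theorem \ref{THMmain} are the numbers $N=2d+1$ with
\begin{equation} \label{EQd}
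2^i\leq d\leq 2^{i+1}-3\quad\text{for some } i\geq 2.
\end{equation}
Corollary \ref{CORdescent} will handle all forms of dimension $N+1$ except those of types $(d+1,0)$ and $(d,2)$. For these we need one more relation.

\subsection{A Relation on Smooth Quadrics}
Let $Q'$ be a smooth quadric of dimension $2d-1$. The group $\CH(\overline{Q'})$ has the basis $h^a, l_a$ $(0\leq a<d)$, where $h$ is the hyperplane class and $l_a$ is the class of an $a$-dimensional linear subspace. Let $T$ be projective homogeneous. Every class on $\overline{Q'}\times\overline T$ can be written uniquely as
$$\sum_{a=0}^{d-1}h^a\times y_a+\sum_{a=0}^{d-1}l_a\times y'_a.$$
We call the $y_a$ its \emph{components}, and the summands $l_a\times y_a'$ its \emph{$l$-terms}. Relations of the following kind go back to Vishik (\cite{Vishik1}), and the proof uses Fino's method (\cite{Fino}).

\begin{proposition} \label{PROPrelation}
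Let $x\in\Ch^m(Q'\times T)$ have components $y_a$. If $0\leq b<d$ and $q\geq m-b\geq 1$, then
$$\sum_{t\geq 0}S^{q-2^t+1}(y_{b-2^t+1})$$
is $F$-rational. Terms with a negative index are omitted.
\begin{proof}
Put $c=2d-1-b$, so that $c\geq d$, and let $p$ be the projection to $T$. We have $c(T_{Q'})=(1+h)^{2d+1}$ modulo $2$. So \eqref{EQRR} gives
$$S^q\big(p_*(h^cx)\big)=\sum_{j=0}^q\binom{-b-2}{j}p_*\big(h^{c+j}S^{q-j}(x)\big).$$
The class $p_*(h^cx)$ has codimension $m-b$. Hence the left side is $\delta\, p_*(h^cx)^2$, where $\delta=1$ if $q=m-b$ and $\delta=0$ otherwise. Choose lifts $\sigma_j\in\CH(Q'\times T)$ of the classes $S^j(x)$. Then
$$\sum_{j=0}^q\binom{-b-2}{j}p_*(h^{c+j}\sigma_{q-j})-\delta\,p_*(h^c\sigma_0)^2=2\theta$$
for some $\theta\in\CH(T)$.

Now extend scalars to $F_\sep$. We have $h^cl_a=0$ for all $a$, and $\deg h^{2d-1}=2$. So for any integral class $\alpha$, the class $p_*(h^{c+j}\alpha)$ is twice the component of $\alpha$ with index $b-j$. In particular the squared term is divisible by $4$. Since $\CH(\overline T)$ is torsion free, we may divide the equation by $2$ and reduce modulo $2$. The operation $S$ sends $l$-terms to $l$-terms, and $S(h^a)=h^a(1+h)^a$. The image of $\theta$ in $\Ch(\overline T)$ is therefore
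$$\sum_{a=0}^{b}\binom{a-b-2}{b-a}S^{q-(b-a)}(y_a).$$
Finally, $\binom{-j-2}{j}=\pm\binom{2j+1}{j}$ is odd exactly when $j+1$ is a power of $2$.
\end{proof}
\end{proposition}

We say that the form defining $Q'$ is \emph{split} if its isotropy index is $d$.

\begin{lemma} \label{LEMsplit}
Suppose that the form defining $Q'$ is split over $F(T)$. If $x\in\Ch(Q'\times T)$ has no $l$-terms, then its components are $F$-rational.
\begin{proof}
Spreading out a linear subspace over $F(T)$ gives $\eta\in\Ch^d(Q'\times T)$ whose only $l$-term is $l_{d-1}\times 1$. The image of $p_*(h^{d-1-a}\eta x)$ in $\Ch(\overline T)$ is then $y_a$.
\end{proof}
\end{lemma}

\subsection{The Inductive Step}
Fix $d$ and $i$ as in \eqref{EQd}, and let $\varphi$, $X$ and $Y$ be as in \S\ref{SECgrass}. Consider the following conditions on an extension $E$ of $F$:
\begin{itemize}
\item[(P1)] $\rat^k(Y_E)=0$ for $1\leq k\leq d-1$;
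\item[(P2)] $\lambda_1$ vanishes on $\rat^{d+1}(X_E)$.
\end{itemize}

\begin{proposition} \label{PROPstep}
Let $\psi$ be any anisotropic form of dimension $2d+2$ over $F$. If {\rm (P1)} and {\rm (P2)} hold over $F$, then they hold over $F(\psi)$.
\begin{proof}
Let $(r,s)$ be the type of $\psi$, so that $r+s=d+1+\frac s2$. If $r=0$, then $\dim_{\mathrm{Izh}}\psi\geq 2^{i+1}>d+1$ by \eqref{EQHL} and \eqref{EQd}. Corollary \ref{CORdescent} thus preserves (P1) in all cases. It also preserves (P2) if $r=0$ or $s\geq 4$. We may therefore assume that $s\in\{0,2\}$.

Let $Q$ be the quadric of $\psi$. Restrict $\psi$ to a hyperplane on which it has type $(d,1)$. Call the resulting form $\psi'$, and let $Q'\subset Q$ be its quadric, which is smooth.

Let $y_0\in\rat^{d+1}(X_{F(\psi)})$. We must show that $\lambda_1(y_0)=0$. Spread $y_0$ out to a class $\widetilde x\in\Ch^{d+1}(Q\times X)$, and let $x$ be its intersection with the Cartier divisor $Q'\times X$. By the K\"unneth formula and Lemma \ref{LEMlambda} (2), over $F_\sep$ we have
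$$x=\sum_{a=0}^{d-1}h^a\times y_a+\varepsilon_1\,l_{d-1}\times w+\varepsilon_0\,l_{d-2}\times 1,$$
with $\varepsilon_0,\varepsilon_1\in\mathbb{F}_2$ and with $y_0$ the given class. Pull $x$ back to $Q'\times P$ and apply the projective bundle theorem over $Q'\times Y$. The coefficients of $\xi^0$ and $\xi^1$ are classes $x_0\in\Ch^{d+1}(Q'\times Y)$ and $x_1\in\Ch^d(Q'\times Y)$, defined over $F$. Over $F_\sep$ they are
$$x_0=\sum_a h^a\times\lambda_0(y_a)+\varepsilon_0\,l_{d-2}\times 1,\qquad x_1=\sum_a h^a\times v_a+\varepsilon_1\,l_{d-1}\times 1,$$
where $v_a:=\lambda_1(y_a)\in\Ch^{d-a}(\overline Y)$. \vspace{.5\baselineskip}

\noindent {\bf Claim.} $v_a=0$ for $2\leq a\leq d-1$. \vspace{.5\baselineskip}

Assume the claim. By \eqref{EQd}, Proposition \ref{PROPrelation} applies to $x$ with $b=q=2^i-1$. It shows that
$$y_0+\sum_{t=0}^{i-1}S^{2^i-2^t}(y_{2^i-2^t})$$
is $F$-rational, so $\lambda_1$ kills this class by (P2). The indices $2^i-2^t$ lie between $2$ and $d-1$. By the claim and Lemma \ref{LEMlambda} (1), $\lambda_1$ also kills each term of the sum. Hence $\lambda_1(y_0)=0$, as required. We now prove the claim in three steps. \vspace{.5\baselineskip}

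\noindent {\it Step 1: $v_{d-k}\in\{0,e_k\}$ for $1\leq k\leq d-1$.} Multiplying $x_1$ by $l_a\times 1$ and pushing forward to $Y$ shows that
\begin{equation} \label{EQva}
v_a\text{ is $E$-rational whenever }\io(\psi'_E)>a.
\end{equation}
We can reach a field $E$ with $\io(\psi'_E)>d-k$ by passing repeatedly to the function field of the anisotropic part of $\psi'$. The forms used have type $(r',1)$ with $r'\geq k$. By Corollary \ref{CORdescent} and (P1), none of $e_1,\ldots,e_{k-1}$ is $E$-rational. Hence $\rat^k(Y_E)\subseteq\{0,e_k\}$ by \eqref{EQJ}. \vspace{.5\baselineskip}

\noindent {\it Step 2: $v_{d-1}=0$.} Suppose that $v_{d-1}=e_1$. Then $\lambda_0(y_{d-1})=e_2$ by Lemma \ref{LEMlambda} (3). As in Step 1, there is an extension $E$ over which $\theta:=(\psi'_E)_{\mathrm{an}}$ has dimension at most $5$ and neither $e_1$ nor $e_2$ is rational.

We first show that $\psi'$ is split over $E(Y)$. Put $E'=E(\theta)$ if $\dim\theta=5$, and $E'=E$ otherwise. By Corollary \ref{CORdescent}, $e_1$ is not $E'$-rational. By \eqref{EQva}, the form $\theta':=(\psi'_{E'})_{\mathrm{an}}$ therefore has dimension $3$, and $e_1$ is $E'(\theta')$-rational. Theorem \ref{THMdescent}, with $m=1$, now forces $\theta'$ to be isotropic over $E'(Y)$. So $\psi'$ is split over $E'(Y)$. This suffices unless $\dim\theta=5$. By \eqref{EQHL}, an anisotropic $5$-dimensional form has isotropy index $1$ over its own function field. In the remaining case, $\theta$ must therefore be isotropic over $E(Y)$. Then $E'(Y)/E(Y)$ is purely transcendental, and $\psi'$ is again split over $E(Y)$.

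Now apply Lemma \ref{LEMsplit} over $E$. The class $x_1$ has the nonrational component $e_1$, and $x_0$ has the nonrational component $e_2$. So both have $l$-terms, that is, $\varepsilon_0=\varepsilon_1=1$.

Next we return to $\widetilde x$. Its K\"unneth component in $\Ch^d(Q_{F_\sep})\otimes\Ch^1(\overline X)$ has the form $\alpha\times w$. The class $\alpha$ is Galois invariant, has dimension $d$, and has odd degree because $\varepsilon_1=1$. If $s=2$, this contradicts Lemma \ref{LEMSpringer}, since $\io(\psi_{F_\sep})=d$. So $s=0$, and $\alpha$ is the class of one of the two families of maximal linear subspaces. Its Galois invariance means that $\psi$ has trivial Arf invariant.

Finally, pass repeatedly to the function field of the anisotropic part of $\varphi$, as long as that part has dimension $\geq 5$. We obtain a field $M$ with $X(M)\neq\emptyset$. By Corollary \ref{CORdescent}, $e_1$ is not $M$-rational. Pulling $\widetilde x$ back along an $M$-point of $X$ gives a $(d-1)$-dimensional cycle on $Q_M$, which has odd degree because $\varepsilon_0=1$. So $\io(\psi_M)\geq d$ by Lemma \ref{LEMSpringer}. As the Arf invariant is trivial, $\psi_M$ is hyperbolic, and so $\psi'_M$ is split. By \eqref{EQva}, $e_1$ is then $M$-rational, a contradiction. \vspace{.5\baselineskip}

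\noindent {\it Step 3: the other components.} Suppose that the claim fails, and take the least $k\geq 1$ with $v_{d-k}\neq 0$. Then $2\leq k\leq d-2$ and $v_{d-k}=e_k$, by Steps 1 and 2. Choose $j\geq 1$ with $2^j\leq k<2^{j+1}$. Apply Proposition \ref{PROPrelation} to $x_1$, with $m=d$ and
$$b=d-k+2^j-1,\qquad q=\begin{cases}2^j-1&\text{if }k<2^{j+1}-1,\\ 2^j&\text{if }k=2^{j+1}-1.\end{cases}$$
The conditions $b<d$ and $q\geq d-b\geq 1$ hold. The terms with $t<j$ vanish by the minimality of $k$, and there are no terms with $t>j$. In the first case we find that $e_k$ is $F$-rational. In the second, $S^1(e_k)=e_{k+1}$ is $F$-rational. Since $k+1\leq d-1$, both conclusions contradict (P1). This proves the claim and the proposition.
\end{proof}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{THMmain}]
Only $N=2d+1$ with $d$ as in \eqref{EQd} remains. Take $F_0$ and $\varphi$ as in Lemma \ref{LEMgeneric}, and let $\mathcal{P}$ be the class of extensions of $F_0$ satisfying (P1) and (P2). It contains $F_0$ and is closed under unions of chains. By Proposition \ref{PROPstep} and Lemma \ref{LEMtower}, there is a field $F\in\mathcal{P}$ over which all forms of dimension $N+1$ are isotropic. Thus $\uh(F)\leq N$. By (P2) and Lemma \ref{LEMlambda} (4), the $N$-dimensional form $\varphi_F$ is anisotropic.
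\end{proof}

\section{The Remaining Values} \label{SECremaining}

For completeness, we recall the known exclusions (\cite{Baeza, MMW}). Suppose that $\uh(F)$ is finite, and write $[F:F^2]=2^k$. An anisotropic form of type $(r,s)$ restricts to an anisotropic quasilinear form of dimension $r+s$. Hence
\begin{equation} \label{EQbound}
r+s\leq 2^k\qquad\text{and}\qquad 2^k\leq\uh(F)\leq 2^{k+1}.
\end{equation}

Suppose that $r\geq 1$ and $r+s=2^k$. The form then restricts to one of the shape $[c,a]\perp\sigma$, where the values of the quasilinear form $\sigma$ make up an $F^2$-hyperplane of $F$. All such hyperplanes are proportional. After scaling and changing basis, we may thus assume that $c=1$ and that the entries of $\sigma$ are the nontrivial squarefree monomials in a $2$-basis of $F$. The restricted form is now a neighbour of a $(k+1)$-fold Pfister form. That Pfister form is anisotropic, so $\uh(F)=2^{k+1}$.

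This excludes $\uh(F)=2^j-1$ for $j\geq 2$. It also shows that if $\uh(F)=2^j-3$ with $j\geq 3$, then an anisotropic form $\varphi$ of that dimension has $s=1$. Since $\varphi^+$ is isotropic, Witt's extension theorem gives $\varphi\simeq\varphi_0\perp\langle c\rangle$ with $\varphi_0$ of trivial Arf invariant. For $j=3$ such a form is a Pfister neighbour, which excludes $5$.

For $j\geq 4$ this last argument fails. So does the argument of \S\ref{SECodd}, because Proposition \ref{PROPrelation} no longer yields a relation with leading term $y_0$.

\begin{question}
For $j\geq 4$, is there a field $F$ of characteristic $2$ with $\uh(F)=2^j-3$?
\end{question}

\end{document}
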